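\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{restateone}{Theorem 1 (restated)}
\newtheorem*{restatetwo}{Theorem 2 (restated)}
\newcommand{\E}{\mathbb{E}}

\title{A Simpler Proof for Online Graph Coloring\\ with Random Arrivals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yoneda and Yoneda recently proved that an $n$-vertex $k$-colorable graph whose vertices arrive in random order can be colored online with $O(k^3 \log^2 k \log^4 n)$ colors in expectation, given $n$ and $k$. We give a short, elementary proof, with the better bound $O(k^2 \log k \log^4 n)$. The algorithm properly colors a random sample and then forgets most of that coloring. Its analysis consists of one symmetry argument and union bounds, which replace the hardcore model and the double counting of histories in the original proof.

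In addition, a variant of the algorithm uses $O(k \log^4 k \log^4 n)$ colors. This lowers the competitive ratio for general graphs from $\widetilde{O}(n^{2/3})$ to $O(\log^9 n)$.
\end{abstract}

\section{Introduction}

In \emph{online coloring}, an algorithm sees a graph one vertex at a time. It has to fix the color of each vertex on arrival, keep adjacent vertices differently colored, and use few colors overall. This paper gives a simple explanation of why few colors suffice when the arrival order is random.

\subsection{Online Coloring}

Under adversarial arrivals, Lov\'asz, Saks, and Trotter (1989) \cite{LST89} color bipartite graphs with $O(\log n)$ colors. For $3$-colorable graphs, the known algorithms, such as that of Vishwanathan (1992) \cite{Vis92}, need polynomially many colors, and a recent preprint \cite{Mag26} gives a lower bound of $n^{1/O(\log^* n)}$. For general graphs, Halld\'orsson and Szegedy (1994) \cite{HS94} showed that every algorithm has competitive ratio $\Omega(n/\log^2 n)$.

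\subsection{The Random-Order Model}

Much better bounds hold if the adversary chooses only the graph and the order is uniformly random.

\begin{itemize}
    \item Yoneda and Yoneda (2026) \cite{YY26} gave an exponential-time algorithm that uses $O(k^3 \log^2 k \log^4 n)$ colors in expectation on $k$-colorable graphs, and deduced a competitive ratio of $\widetilde{O}(n^{2/3})$. They conjectured that $O(k \log n)$ colors and a ratio of $O(\log n)$ are possible.
    \item Xu, Li, and Li (2026) \cite{XLL26} showed that $\Omega(\log n)$ colors are necessary even for bipartite graphs.
\end{itemize}

To our knowledge, the proof in \cite{YY26} is so far the only proof of a polylogarithmic bound for $k \geq 3$. It samples a sequence of independent sets from the hardcore model. Estimates of the partition function bound the length of this sequence. An injection between entire histories of the algorithm, together with a comparison of their probabilities, then shows that the resulting parts of the graph have small degrees.

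\subsection{Our Contribution}

We prove the main theorem of \cite{YY26} by a simpler argument, in a slightly stronger form.

\begin{theorem} \label{thm:main}
    Given $n$ and $k$, a randomized online algorithm can color every $k$-colorable $n$-vertex graph that arrives in random order with $O(k^2 \log k \log^4 n)$ colors in expectation.
\end{theorem}

The proof consists of five short lemmas and assumes only elementary probability. A refinement, which is not needed for Theorem~\ref{thm:main}, comes within polylogarithmic factors of both conjectures above.

\begin{theorem} \label{thm:ratio}
    The bound in Theorem~\ref{thm:main} can be replaced by $O(k \log^4 k \log^4 n)$. Given only $n$, a randomized online algorithm can attain competitive ratio $O(\log^9 n)$ under random arrivals.
\end{theorem}

\subsection{Overview of the Algorithm}

We keep the outer framework of \cite{YY26}. The first half of the vertices is colored recursively. It is also used to learn, level by level, ``bins'' of small maximum degree, and First-Fit colors the second half inside these bins. What changes is how a level is built and analyzed. We use three independent samples, called \emph{anchors}, \emph{witnesses}, and \emph{probes}. There are many more witnesses than anchors, and many more anchors than probes.

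\paragraph{Building the Bins.} We properly $k$-color the anchors and witnesses together, and keep only the colors of the anchors. A vertex is a \emph{candidate} for color $c$ if it has no adjacent anchor of color $c$. Bin $c$ consists of the candidates for $c$ that are not adjacent to any probe that is also a candidate for $c$. Small degree is then immediate: if a vertex has many neighbors among the candidates, one of them is very likely to be a probe.

\paragraph{Why the Bins Cover Many Vertices.} Every witness is a candidate for its own color. By a symmetry argument, the few probes remove only a small fraction of the witnesses, so the bins cover most witnesses. On the other hand, the bins depend on the witnesses only through the colors of the anchors. There are too few such colorings for any of them to do much better on the witnesses than on the whole graph. Hence each level covers, in expectation, at least half of the remaining vertices.

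\paragraph{Origins of the Ideas.} Besides the framework, we take from \cite{YY26} the method for handling unknown $k$ in Theorem~\ref{thm:ratio}. Classifying vertices by their neighbors in a small colored sample, with a union bound over its colorings, is due to Goldreich, Goldwasser, and Ron \cite{GGR98}. Fingerprints play a similar role in the container method; see Blais and Seth \cite{BS23}. Rubinstein's secretary algorithm \cite{Rub16} (see also \cite{RS26}) likewise stays compatible with a solution on a sample and controls overfitting by a union bound over small sets. Our degree bound is the standard sampling argument used for random greedy independent sets \cite{BFS12}, and our symmetry step is a leave-one-out argument as in \cite{HLW94}.

\subsection{Organization}

Section~\ref{sec:prelim} fixes the model, and Section~\ref{sec:samples} proves two standard facts about sampling. Section~\ref{sec:algorithm} describes the algorithm, and Section~\ref{sec:analysis} completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:ratio} proves Theorem~\ref{thm:ratio}, and Section~\ref{sec:conclusion} discusses what remains open.

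\section{Preliminaries} \label{sec:prelim}

\begin{definition}[Random-Order Online Coloring]
    A graph $G = (V, E)$ is fixed, and the algorithm is told $n = |V|$ but not $G$. The vertices arrive in a uniformly random order $v_1, \dots, v_n$. On the arrival of $v_i$, the algorithm learns its neighbors among $v_1, \dots, v_{i-1}$ and irrevocably gives it a color that none of them has. Running time is unrestricted.
\end{definition}

\emph{First-Fit} always takes the least color that is allowed. On a graph of maximum degree at most $\Delta$, it uses at most $\Delta + 1$ colors in any order.

For $S \subseteq V$, let $G[S]$ be the induced subgraph, let $N(S)$ be the set of vertices with a neighbor in $S$, and let $\mu(S) := |S|/n$. We write $[k] := \{1, \dots, k\}$ and $h := \lceil \log_2 k \rceil$. The asymptotic bounds are for $n, k \geq 2$, since otherwise one color suffices.

\section{Independent Samples} \label{sec:samples}

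A \emph{sample} is a uniformly random vertex of $V$. Independent samples may coincide. The first lemma, which is folklore, is our only use of the random order.

\begin{lemma} \label{lem:iid}
    After $m$ arrivals, the algorithm can generate $m$ independent samples, all of which have already arrived.
\end{lemma}

\begin{proof}
    Suppose that the distinct vertices generated so far are $v_1, \dots, v_d$, where initially $d = 0$. Draw $j \in [n]$ uniformly. Output $v_j$ if $j \leq d$, and $v_{d+1}$ otherwise. Given the earlier outputs, $v_{d+1}$ is uniform over the other $n - d$ vertices, so every vertex is output with probability $1/n$.
\end{proof}

The second lemma is a form of Occam's razor \cite{BEHW87}: a set that is chosen from a small family and contains few samples is itself small.

\begin{lemma} \label{lem:occam}
    Let $y_1, \dots, y_b$ be independent samples, and put $\ell(S) := |\{j : y_j \in S\}|$. Let $\mathcal{B}$ be a random family of subsets of $V$ that is independent of these samples. Then every random member $B \in \mathcal{B}$, even one chosen after seeing the samples, satisfies
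    \[
        \E[\mu(B)] \leq \frac{2}{b} \cdot \E\bigl[\ell(B) + \ln |\mathcal{B}|\bigr].
    \]
\end{lemma}

\begin{proof}
    By conditioning, we may assume that $\mathcal{B}$ is fixed. For each fixed $S$, we have $\E[e^{-\ell(S)}] = (1 - (1 - 1/e)\mu(S))^b \leq e^{-b\mu(S)/2}$. By Jensen's inequality,
    \[
        e^{\E[b\mu(B)/2 - \ell(B)]}
        \leq \E\bigl[e^{b\mu(B)/2 - \ell(B)}\bigr]
        \leq \sum_{S \in \mathcal{B}} \E\bigl[e^{b\mu(S)/2 - \ell(S)}\bigr]
        \leq |\mathcal{B}|.
    \]
    Taking logarithms proves the lemma.
\end{proof}

\section{The Algorithm} \label{sec:algorithm}

\subsection{Basic Strategy}

The algorithm has $r$ levels, each with $s$ probes, $a$ anchors, and $b$ witnesses. With $w := 1 + 8k + 64kh$, we set
\[
    r := \lfloor \log_2 n \rfloor + 1, \qquad
    s := \left\lfloor \frac{n}{2rw} \right\rfloor, \qquad
    a := 8ks, \qquad
    b := 8ha.
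\]
If $s = 0$, then $n < 2rw$, and we give every vertex its own color. Otherwise, we color the first $\lfloor n/2 \rfloor$ vertices recursively and use a new set of colors for the rest. The levels need $r(s + a + b) = rws \leq \lfloor n/2 \rfloor$ independent samples in total, which Lemma~\ref{lem:iid} supplies from the first half.

\subsection{Algorithm Details}

\paragraph{(1) The Learning Phase.} Algorithm~\ref{alg:level} takes the set $U$ of vertices not yet covered, creates $k$ bins, and returns the set that is still uncovered. Starting from $U_0 := V$, we set $U_i := \textsf{LEVEL}(U_{i-1})$ for $i = 1, \dots, r$. This creates $rk$ bins, which may overlap.

\begin{algorithm}[h]
    \caption{$\textsf{LEVEL}(U)$: One level of the learning phase.}
    \label{alg:level}
    \begin{algorithmic}[1]
        \State Take fresh samples: anchors $x_1, \dots, x_a$, witnesses $y_1, \dots, y_b$, and probes $z_1, \dots, z_s$
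        \State $X, Y, Z \gets$ the sets of anchors, witnesses, and probes that lie in $U$
        \State $\varphi \gets$ a uniformly random proper $k$-coloring of $G[X \cup Y]$
        \For{each $c \in [k]$}
            \State $C_c \gets U \setminus N(X \cap \varphi^{-1}(c))$ \Comment{the candidates for $c$}
            \State $J_c \gets C_c \setminus N(Z \cap C_c)$ \Comment{the bin for $c$}
        \EndFor
        \State \Return $U' := U \setminus (J_1 \cup \dots \cup J_k)$
    \end{algorithmic}
\end{algorithm}

These sets include vertices that have not arrived, so the algorithm stores only the samples and their colors. By induction on the level, the edges from a vertex to the samples determine which of the sets contain it. Thus membership can be decided for every vertex that has arrived.

\paragraph{(2) The Output Phase.} Each vertex of the second half is assigned to the first bin that contains it. Every bin runs First-Fit, with its own palette, on the vertices assigned to it. A vertex in no bin, that is, a vertex of $U_r$, receives a color of its own. The resulting coloring is always proper.

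\section{Analysis} \label{sec:analysis}

The samples of a level are independent of all earlier levels. In the three lemmas below, we therefore consider one call to $\textsf{LEVEL}(U)$ with $U$ fixed.

\subsection{Number of Levels}

We first show that few witnesses remain uncovered, and then transfer this to all of $U$.

\begin{lemma} \label{lem:witness}
    For every $j \in [b]$, we have $\Pr[y_j \in U'] \leq \mu(U)/8$.
\end{lemma}

\begin{proof}
    For a fixed vertex $z$, call a position of the sequence $(x_1, \dots, x_a, y_j)$ \emph{$z$-unique} if it holds a neighbor of $z$ in $U$, and no other position holds a neighbor of $z$ in $U$ with the same color under $\varphi$. At most $k$ positions are $z$-unique. Permuting the $a + 1$ positions changes neither the distribution of the samples nor the set $X \cup Y$ on which $\varphi$ is drawn. So all positions are equally likely to be $z$-unique, and this probability is at most $k/(a+1)$.

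    Suppose that $y_j \in U'$, and let $c := \varphi(y_j)$. Since $\varphi$ is proper, $y_j \in C_c$. Since $y_j \notin J_c$, it is adjacent to some probe $z_i \in C_c$. This probe lies in $U$ and has no adjacent anchor of color $c$, so the last position is $z_i$-unique. The probes are independent of the anchors, the witnesses, and $\varphi$. A union bound over $i$ therefore gives
    \[
        \Pr[y_j \in U'] \leq s \cdot \mu(U) \cdot \frac{k}{a+1} \leq \frac{\mu(U)}{8}. \qedhere
    \]
\end{proof}

\begin{lemma} \label{lem:halving}
    $\E[|U'|] \leq |U|/2$.
\end{lemma}

\begin{proof}
    Given $X$ and $Z$, the set $U'$ is determined by the restriction of $\varphi$ to $X$. Let $\mathcal{B}$ be the family of sets obtained by letting this restriction range over all maps $X \to [k]$. Then $U' \in \mathcal{B}$, the family $\mathcal{B}$ is independent of the witnesses, and
    \[
        \E[\ln |\mathcal{B}|] \leq \E[|X|] \ln k \leq a \mu(U) h = b\mu(U)/8.
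    \]
    By Lemma~\ref{lem:witness}, also $\E[\ell(U')] \leq b\mu(U)/8$. Lemma~\ref{lem:occam} now gives $\E[\mu(U')] \leq \mu(U)/2$.
\end{proof}

\subsection{Maximum Degrees}

\begin{lemma} \label{lem:degree}
    Let $\Delta := (2n \ln n)/s$. For each $c \in [k]$, the maximum degree of $G[J_c]$ is at most $\Delta$ with probability at least $1 - 1/n$.
\end{lemma}

\begin{proof}
    Condition on $C_c$, which is independent of the probes. A vertex with more than $\Delta$ neighbors in $C_c$ belongs to $J_c$ only if all $s$ probes miss these neighbors. This has probability at most $e^{-s\Delta/n} = 1/n^2$. As $J_c \subseteq C_c$, a union bound over the vertices finishes the proof.
\end{proof}

\subsection{The Total Number of Colors} \label{subsec:total}

\begin{restateone}
    Given $n$ and $k$, a randomized online algorithm can color every $k$-colorable $n$-vertex graph that arrives in random order with $O(k^2 \log k \log^4 n)$ colors in expectation.
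\end{restateone}

\begin{proof}
    If $s = 0$, we use fewer than $2rw = O(k \log k \log n)$ colors. Otherwise $s \geq n/(4rw)$, so $\Delta \leq 8rw \ln n$. By Lemma~\ref{lem:degree}, each bin uses at most $(\Delta + 1) + n \cdot \frac{1}{n}$ colors in expectation. By Lemma~\ref{lem:halving}, $\E[|U_r|] \leq n/2^r \leq 1$. The expected number of colors on the second half is thus at most
    \[
        rk(\Delta + 2) + 1 = O(r^2 k w \log n) = O(k^2 \log k \log^3 n).
    \]
    Conditioned on the set of the first $\lfloor n/2 \rfloor$ vertices, the recursive call receives a fixed $k$-colorable graph in uniformly random order, so the same bounds apply to it. Summing over the at most $\log_2 n + 1$ calls proves the theorem.
\end{proof}

\section{The Competitive Ratio} \label{sec:ratio}

Lemma~\ref{lem:witness} loses a factor of $k$ because a probe acts on every color for which it is a candidate. To avoid this loss, we let each probe act on one random color, and repeat this $h$ times.

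\begin{restatetwo}
    The bound in Theorem~\ref{thm:main} can be replaced by $O(k \log^4 k \log^4 n)$. Given only $n$, a randomized online algorithm can attain competitive ratio $O(\log^9 n)$ under random arrivals.
\end{restatetwo}

\begin{proof}
    We use the parameters $w := h + 32h^2 + 1024h^3$, $r := \lfloor 8 \ln n \rfloor + 1$, $s := \lfloor n/(2rw) \rfloor$, $a := 32h^2 s$, and $b := 32ha$. A level now has $h$ groups of $s$ probes, so it again takes $ws$ samples. Let $Z_t$ be the set of probes of group $t$ that lie in $U$.

    Define $X$, $Y$, $\varphi$, and $C_c$ as before, and give each $v \in U$ the list $L_1(v) := \{c : v \in C_c\}$. In stage $t = 1, \dots, h$, every $v \in U$ with $L_t(v) \neq \emptyset$ independently picks a uniformly random color from $L_t(v)$. Let $C_{t,c}$ be the set of vertices that pick $c$, and define
    \[
        J_{t,c} := C_{t,c} \setminus N(Z_t \cap C_{t,c}), \qquad
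        L_{t+1}(v) := \{c \in L_t(v) : v \notin N(Z_t \cap C_{t,c})\}.
    \]
    The $hk$ sets $J_{t,c}$ are the bins, and $U'$ is the rest of $U$. Note that $v$ lies in a bin of stage $t$ exactly when its pick belongs to $L_{t+1}(v)$. Membership is still decidable online, by drawing the random bits of each vertex when it arrives. The proof of Lemma~\ref{lem:degree} applies to each $J_{t,c}$, because $C_{t,c}$ is independent of the probes of group $t$.

    \medskip\noindent\emph{Few lists become empty.} Let $B := \{v \in U : L_{h+1}(v) = \emptyset\}$. For a fixed $z \in U$, let $d_c$ count, with multiplicity, the anchors and witnesses in $U$ that have color $c$ and are adjacent to $z$. Let $D(z) := \max_{c \in L_1(z)} d_c$, or $0$ if $L_1(z)$ is empty. Given $\varphi$ and the multiset of all $a + b$ anchors and witnesses, the anchors are a uniformly random choice of $a$ of its elements. So $c \in L_1(z)$ has conditional probability at most $e^{-a d_c/(a+b)}$, and
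    \[
        \E[D(z)] \leq \int_0^\infty \min\bigl\{1,\, k e^{-a\tau/(a+b)}\bigr\}\, d\tau
        = (1 + \ln k)\frac{a+b}{a} \leq \frac{4hb}{a}.
    \]
    Every witness $y \in U$ has $\varphi(y) \in L_1(y)$. If $y \in B$, then in some stage $t$ an adjacent probe $z \in Z_t$ picked $\varphi(y)$. A probe $z$ picks at most one color in its stage, and this color is in $L_1(z)$, so it accounts for at most $D(z)$ witnesses. Since the probes are independent of the function $D$,
    \[
        \E[\ell(B)] \leq hs \cdot \mu(U) \cdot \frac{4hb}{a} = \frac{b\mu(U)}{8}.
    \]
    Given $X, Z_1, \dots, Z_h$, the set $B$ is determined by the colors of the anchors and by the pick, if any, of each probe in its stage. Hence $B$ belongs to a family $\mathcal{B}$ of at most $(k+1)^{|X| + |Z_1| + \dots + |Z_h|}$ sets that is independent of the witnesses. We have $\E[\ln |\mathcal{B}|] \leq (a + hs)\mu(U) \cdot 2h \leq b\mu(U)/8$, so Lemma~\ref{lem:occam} gives $\E[|B|] \leq |U|/2$.

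    \medskip\noindent\emph{A constant fraction is covered.} Condition on all samples, on $\varphi$, and on all picks of the probe vertices. This fixes every list. Suppose that $v \in U \setminus B$ is not a probe. Its list shrinks from size at most $2^h$ to size at least $1$, so $|L_{t+1}(v)| \geq |L_t(v)|/2$ for some $t$. Its pick in that stage is still uniform, so $v$ lies in a bin with probability at least $1/2$. The expected number of probes in $U$ is at most $hs\mu(U) \leq |U|/4$. Therefore,
    \[
        \E[|U \setminus U'|] \geq \frac{1}{2}\left(|U| - \frac{|U|}{2} - \frac{|U|}{4}\right) = \frac{|U|}{8},
    \]
    and $\E[|U_r|] \leq n e^{-r/8} \leq 1$. As in Section~\ref{subsec:total}, the second half takes at most $rhk(\Delta + 2) + 1 = O(k h^4 \log^3 n)$ colors in expectation, and the recursion proves the first claim.

    \medskip\noindent\emph{Unknown $k$.} Following \cite{YY26}, simulate one copy of the algorithm for each $k = 2, 4, \dots, 2^{\lceil \log_2 n \rceil}$, with disjoint palettes. A copy that cannot $k$-color its samples gives every later vertex a new color. After all copies have colored the current vertex, output the color given by a copy that has used the fewest colors. Fix a copy whose $k$ lies between the chromatic number $\chi(G)$ and $2\chi(G)$, and let $Q$ be its final number of colors. Every color that we output is among the first $Q$ colors used by its copy. The expected total is therefore at most $\lceil \log_2 n \rceil \cdot \E[Q] = O(\chi(G) \log^9 n)$.
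\end{proof}

\section{Conclusion} \label{sec:conclusion}

We showed that polylogarithmic online coloring under random arrivals follows from coloring a sample and keeping a small part of the result. The four factors of $\log n$ come from the recursion, the number of levels, the division of the samples among the levels, and the union bound in Lemma~\ref{lem:degree}. One factor is necessary \cite{XLL26}. Whether $O(k \log n)$ colors suffice, as conjectured in \cite{YY26}, remains open.

\end{document}
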